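\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{\sc Example}
\numberwithin{equation}{section}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pf}{\mathbb P}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Rc}{\mathcal R}
\newcommand{\ind}{\mathbf 1}
\newcommand{\e}{\varepsilon}
\newcommand{\im}{\mathrm i}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Deposition with surface relaxation]{Deposition with surface relaxation
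and the Edwards--Wilkinson equation in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Particles fall on $\Z^d$ at Poisson times, and each settles on the lowest column
in a finite neighborhood. This is Family's model, the standard lattice model of
the Edwards--Wilkinson universality class. We prove that, from a flat or tilted
initial state, its height fluctuations converge to the solution of the additive
stochastic heat equation with a positive definite diffusion matrix. The theorem
holds in every dimension, at every slope, and for all neighborhoods that connect
the lattice. In one dimension individual heights fluctuate on the scale
$t^{1/4}$, with the Gaussian limit known for the random average process. The
dynamics is nonlinear and irreversible, it has no small parameter, and its
invariant distributions are not known explicitly. The proof rests on the
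observation that one extra particle performs a doubly stochastic random walk in
the space-time environment of the other particles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Fluctuations in the Edwards--Wilkinson class}
Drop a particle on a random column and let it move to the lowest column nearby.
Family \cite{Fam} simulated this rule in 1986 and found that in one dimension
the width of the surface grows like $t^{1/4}$. This is the exponent of the
equation
\be
\partial_tz=\nabla\cdot D\nabla z+\sigma\dot W \label{EW}
\ee
of Edwards and Wilkinson \cite{EW}, in which $\dot W$ is space-time white noise.
The model has since become the textbook example of the universality class of
\eqref{EW}; see \cite{BS}. To our knowledge its membership in the class has not
been proved in any dimension.

Rigorous derivations of \eqref{EW} are mainly of two kinds.

(i) The dynamics is linear. This covers independent walks \cite{Sep}, the harness
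process \cite{SZ}, and the random average process of Ferrari and Fontes
\cite{FF}. Bal\'azs, Rassoul-Agha and Sepp\"al\"ainen \cite{BRS} found the
space-time limit of the last of these. They suggested that it is universal, and
they noted that the known systems with exponent $1/4$ are those whose macroscopic
flux is linear.

(ii) An explicit invariant distribution is available, as for gradient interface
models \cite{NS,GOS} and for the lattice gases in \cite{KL}.

Family's model is of neither kind. Its growth speed does not depend on the slope,
so its flux is linear, but its local rule is nonlinear and discontinuous. In this
paper we prove convergence to \eqref{EW} for this model and for all rules of the
same form, in all dimensions.

\subsection*{A random walk in a space-time random environment}
In \cite{BRS} heights are represented through a dual walk, which exists because
the dynamics is linear. Here a walk describes the \emph{response} of the height
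to one extra particle. Its law, given the history of the surface, evolves by
local averaging. Thus the response of the nonlinear model is governed by a
random average process with doubly stochastic weights. By a martingale
representation, the limit of the height follows from homogenization for this
walk.

The difficulty is that the walk is not elliptic. It cannot cross a cliff in the
surface, and at the outset we know only that height differences have a finite
mean. Most of the paper is spent proving that cliffs do not obstruct the walk.

\subsection*{Scope of the limit theorems}
We prove convergence of finite-dimensional distributions from initial states
within bounded distance of a plane. In dimensions $d\ge2$ the limit is not a
function, so heights are integrated against test functions. We do not prove
tightness in path space. We also do not identify the scaling limit of the
invariant distribution, which should be a Gaussian free field.

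\subsection*{Related work}
When the neighborhoods are the edges of a graph, the model is greedy two-choice
allocation, studied by Peres, Talwar and Wieder \cite{PTW}. Bansal and Feldheim
\cite{BF} record the conjecture that the loads on a cycle have a Brownian limit,
and a suggestion of Peres that on general graphs they behave like a free field.
On the cycle of length $n$, the gap between the largest and smallest load is
$O(n)$ in equilibrium \cite{OSZ}. Okechukwu \cite{Ok} proved a lower bound of
order $\sqrt n$ by showing that influence spreads at most diffusively. A linear
variant is treated in \cite{ANS,Kr}. For the equilibrium surface of the random
average process see \cite{FMZ}.

We borrow several tools. The passage from fluctuations to homogenization is in
the spirit of \cite{NS,GOS}. The hyperbolic cosine potential comes from
\cite{PTW}. The device of bounding a gradient by dissipation at later times is
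due to Mourrat and Otto \cite{MO}. It is used in \cite{BR,BP} to prove invariance
principles among degenerate dynamic conductances, under moment hypotheses that
are not available to us in $d\ge2$. We also use two-scale convergence
\cite{All,ZP}, Davies' exponential weights, Nash's entropy and $L^2$ arguments,
and an iteration of De Giorgi's type.

\subsection*{Organization of the paper}
Section \ref{model} defines the model and states the main theorems. Section
\ref{walk} introduces the walk and states its limit theorem. Section \ref{prelim}
collects estimates that need no ellipticity. Section \ref{reg} proves that the
surface is regular. Section \ref{walkproof} proves the limit theorem for the
walk, and Section \ref{heightproof} those for the height.

\subsection*{Notation}
We write $|x|$ for the $\ell^1$ norm, $\Lambda_R=[-R,R]^d\cap\Z^d$, and
$|\nabla g|(x)=\sum_k|g(x+e_k)-g(x)|$. The average of $g$ over a finite set $B$
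is $\avg_Bg$, and $\osc_Bg=\max_Bg-\min_Bg$. Constants $C,c>0$ can change from
line to line. Given a large parameter $m$, an event holds \emph{with overwhelming
probability} (w.o.p.) if it fails with probability $O(m^{-A})$ for every $A$. A
quantity of that size is called \emph{negligible}.

For $\ell\ge1$ let $\pi_\ell$ be the probability distribution on $\Z^d$
proportional to $e^{-|x|/\ell}$. It is bounded by $C\ell^{-d}$, and its first and
second differences have $\ell^1$ norms $O(\ell^{-1})$ and $O(\ell^{-2})$.
Changing one coordinate at a time gives the Poincar\'e inequality
\be
\sum_{x,y}\pi_\ell(x)\pi_\ell(y)|g(x)-g(y)|\le C\ell\sum_x\pi_\ell(x)|\nabla g|(x).
\label{poinc}
\ee
For $L\ge\ell$ we have $\pi_L=\lambda*\pi_\ell$, where $\lambda$ is a product of
mixtures of $\delta_0$ and the one-dimensional $\pi_L$. This can be checked with
Fourier transforms.

\section{Deposition with surface relaxation}\label{model}

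A \emph{rule} is a list $A_1,\dots,A_q$ of finite nonempty subsets of $\Z^d$,
each with a linear order. Repetitions are allowed. Our only assumption on the
rule is that
\be
\text{the differences $a-a'$ with $a,a'\in A_\alpha$, $1\le\alpha\le q$, generate $\Z^d$.}
\label{conn}
\ee
A \emph{channel} is a pair $i=(z,\alpha)\in\Z^d\times\{1,\dots,q\}$. Its position
is $z_i=z$ and its neighborhood is the ordered set $A_i=z+A_\alpha$. Given a
height function $h:\Z^d\to\Z$, the \emph{target} $X_i(h)$ is the first site of
$A_i$ at which $h$ attains its minimum over $A_i$.

Channels fire at the times of independent rate one Poisson processes. When $i$
fires, $h$ becomes $h+\delta_{X_i(h)}$. The rates are bounded and the range is
finite, so this defines a Markov process $h_t$ with finite speed of propagation.
Let $\Fc_t$ be generated by $h_0$ and the firings up to time $t$. Expectation
from a deterministic initial state $h$ is denoted by $\E_h$.

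\begin{example}
Let $A=\{x:|x|\le r\}$ and list all orderings of $A$ that begin with $0$. A
particle stays where it fell if that column is among the lowest within distance
$r$. Otherwise it picks one of the lowest uniformly. Up to a constant change of
the time unit, this is Family's model with range $r$.
\end{example}

\begin{example}
The sets $\{0,e_k\}$, $1\le k\le d$, each in both orders, give greedy two-choice
allocation on $\Z^d$ with ties broken at random.
\end{example}

The initial state is independent of the Poisson processes. Call it \emph{planar
with slope} $\rho\in\R^d$ if the law of its increments is translation invariant
and $\sup_x|h_0(x)-\rho\cdot x|\le C_0$ almost surely for some constant $C_0$.
Examples are $h_0\equiv0$, and $h_0(x)=\lfloor\rho\cdot x+U\rfloor$ with $U$
uniform on $[0,1)$. By translation invariance, $\E h_t(x)=\E h_0(x)+qt$.

\begin{theorem}\label{thm-inv}
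Let $h_0$ be planar with slope $\rho$. The law of the increments of $h_t$,
averaged over $t\in[0,S]$, converges as $S\to\infty$ to an invariant distribution
$\nu_\rho$ that depends only on the rule and on $\rho$. Under $\nu_\rho$ the
increments have mean $\rho$ and finite moments of all orders.
\end{theorem}

For $\varphi\in C_c^\infty(\R^d)$ define the fluctuation field
\[
z_N(t,\varphi)=N^{-1-d/2}\sum_x\varphi(x/N)
\bigl(h_{N^2t}(x)-\E[h_{N^2t}(x)\,|\,h_0]\bigr).
\]
If $h_0\equiv0$, the centering is simply $qN^2t$. Here is the main result.

\begin{theorem}\label{thm-main}
Let $d\ge1$ and assume \eqref{conn}. For every $\rho\in\R^d$ there is a symmetric
positive definite matrix $D=D(\rho)$ with the following property. If $h_0$ is
planar with slope $\rho$, the finite-dimensional distributions of
$\{z_N(t,\varphi)\}$ converge as $N\to\infty$ to those of the solution of
\[
\partial_tz=\nabla\cdot D\nabla z+\sqrt q\,\dot W,\qquad z(0,\cdot)=0.
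\]
That is, with $P_t=e^{t\nabla\cdot D\nabla}$, the limit is centered Gaussian and
\[
Ez(s,\varphi)z(t,\psi)=q\int_0^{s\wedge t}\!\!\int_{\R^d}
P_{s-r}\varphi\;P_{t-r}\psi\;dx\,dr.
\]
\end{theorem}

In one dimension no test function is needed.

\begin{theorem}\label{thm-1d}
Let $d=1$ and let $h_0$ be planar with slope $\rho$. The finite-dimensional
distributions of
\[
N^{-1/2}\bigl(h_{N^2t}(\lfloor Nx\rfloor)-\rho Nx-qN^2t\bigr),\qquad t\ge0,\ x\in\R,
\]
converge to those of the centered Gaussian process with covariance
\be
Ez(s,x)z(t,y)=\frac q{4D}\int_{2D|t-s|}^{2D(t+s)}\frac{e^{-(x-y)^2/2v}}{\sqrt{2\pi v}}\,dv.
\label{cov1}
\ee
Moreover $\Var h_t(0)\sim q\sqrt{t/(2\pi D)}$ as $t\to\infty$.
\end{theorem}

Covariance \eqref{cov1} is the function $\Gamma_q$ of \cite{BRS}, with the
constants there taken as $\sigma_a^2=2D$ and $\kappa=q/(2D)$.

\section{The walk of an extra particle}\label{walk}

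\subsection{Definition of the walk}
A \emph{landing} is a space-time point $e=(x,s)$ at which the height jumps. Its
\emph{group} is $G_e=\{i:X_i(h_{s-})=x\}$. Groups have bounded size and diameter.
Given the whole height trajectory, the channels that caused the landings are
independent, and each is uniform on its group.

Run the process from $h$ and from $h+\delta_y$ with the same firings. Raising a
site other than the target does not change the target. Hence, if a channel $k$
with $X_k(h)\ne y$ fires, both states receive a particle at the same site. If
$X_k(h)=y$, the states become $\tilde h=h+\delta_y$ and
$\tilde h+\delta_{X_k(\tilde h)}$. So the two states always differ by exactly one
particle. In particular, the dynamics preserves the order of height functions.

The extra particle waits at $y$ until the first landing there. From then on it
sits at $X_{\iota_t}(h_t)$, where $\iota_t$ is the last channel that fired onto
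it. If the particle comes from an extra firing of $i$ at time $s$, this
description holds at once with $\iota_s=i$.

Let $\omega$ denote the collection of landings with their groups. Given the
height trajectory, $\iota_t$ is a Markov chain whose law $P^\omega$ depends only
on $\omega$. At each landing $e$ with $\iota\in G_e$, it moves to a uniform
element of $G_e$. So its distribution $w(t)=(w_i(t))_i$ obeys this rule:
\be
\text{at each landing $e$, the values $w_i$, $i\in G_e$, are replaced by their mean.}
\label{avg}
\ee
We use \eqref{avg} also for signed initial values. Each step is an orthogonal
projection that preserves $\sum_iw_i$. If $\Delta_ew$ is the change at $e$, then
\be
\|w(t)\|_2^2+\sum_{e\text{ in }(s,t]}\|\Delta_ew\|_2^2=\|w(s)\|_2^2 .
\label{energy}
\ee
The \emph{backward solution} $u(i,s)=E^\omega[g(\iota_t)\,|\,\iota_s=i]$ is
obtained from $g$ by the same projections in reverse order. It satisfies
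\eqref{energy} with time reversed.

The walk enters through the Clark--Ocone formula \cite{LP}. Let $F$ be a square
integrable function of $h_0$ and the firings in $[0,t]$. Let $\partial_{i,s}F$ be
its change under an extra firing of $i$ at time $s$, and let $M_i$ be the
compensated Poisson process of channel $i$. Then
\be
F-\E[F\,|\,h_0]=\sum_i\int_0^t\E[\partial_{i,s}F\,|\,\Fc_{s-}]\,dM_i(s). \label{CO}
\ee

\subsection{Limit for the walk}

\begin{theorem}\label{thm-walk}
For each $\rho$ there is a symmetric positive definite $D(\rho)$ such that the
following holds. Let $h_0$ be planar with slope $\rho$, let
$\varphi\in C_c^\infty(\R^d)$, and let $t_N/N^2\to t>0$. Put
$u_N(i,s)=E^\omega[\varphi(z_{\iota_{t_N}}/N)\,|\,\iota_s=i]$. Then
\[
N^{-d-2}\int_0^{t_N}\E\sum_i\bigl(u_N(i,s)-P_{(t_N-s)/N^2}\varphi(z_i/N)\bigr)^2ds
\longrightarrow0.
\]
\end{theorem}

\section{Preliminaries on the walk}\label{prelim}

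In this section initial states are deterministic, and constants do not depend on
them.

\begin{lemma}\label{conc}
Let $\phi$ be summable and $F=\sum_x\phi(x)(h_t(x)-\E h_t(x))$. Then
$\E F^2\le Ct\|\phi\|_2^2$. If $|\phi|\le2$, then
$\E e^F\le\exp(Ct\|\phi\|_2^2)$.
\end{lemma}

\begin{proof}
Here $\partial_{i,s}F=\phi(X_{\iota_t}(h_t))$. So the integrand in \eqref{CO} is
a conditional expectation of the backward solution with terminal values
$\phi(X_i(h_t))$. It is bounded by $\|\phi\|_\infty$, and its $\ell^2$ norm in
$i$ is at most $C\|\phi\|_2$. The claims follow from the isometry and from the
exponential martingale.
\end{proof}

Given a large parameter $m$, call $h$ \emph{tempered} if
$|h(x)-h(0)|\le e^{C\log^2m}(1+|x|)^{d+2}$ for all $x$. Up to the value of $C$,
this property is unaffected if $m$ is replaced by a power of $m$ or the origin is
moved a polynomial distance. It persists w.o.p.\ for a polynomial time.

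\begin{lemma}[Locality]\label{local}
Fix $\e>0$. If two tempered initial states agree on $\Lambda_m$, then w.o.p.\ the
two processes agree on $\Lambda_{m/2}$ up to time $m^{2-\e}$.
\end{lemma}

\begin{proof}
Let $\lambda\in\R^d$ with $|\lambda|\le1$. By the Cauchy--Schwarz inequality,
averaging over a group $G$ multiplies $\sum_{i\in G}w_i^2e^{2\lambda\cdot z_i}$
by at most
$\avg_Ge^{2\lambda\cdot z_i}\,\avg_Ge^{-2\lambda\cdot z_i}\le1+C|\lambda|^2$.
Each channel is affected by landings at a bounded rate. Hence
\be
\E\sum_iw_i(t)^2e^{2\lambda\cdot z_i}\le e^{C|\lambda|^2t}\sum_iw_i(0)^2e^{2\lambda\cdot z_i}.
\label{davies}
\ee
Take $|\lambda|=T^{-1/2}$ with $T=m^{2-\e}$ and sum over integer times. In a unit
of time the walk makes at most a Poisson number of bounded steps. So, from any
initial state, an extra particle travels distance $r$ by time $T$ with
probability at most $CT^Ce^{-cr/\sqrt T}$. Now turn one state into the other one
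particle at a time, and add up these probabilities.
\end{proof}

Two channels \emph{overlap} if their neighborhoods meet. By \eqref{conn} the
overlap graph is connected. Two channels are \emph{linked} during a time interval
if both belong to the group of some landing in that interval.

\begin{lemma}\label{link}
Let $\Cc$ be a finite connected family of channels, $B=\bigcup_{k\in\Cc}A_k$, and
$\osc_Bh_0\le K$. Each of the following events has probability at least
$c(\Cc,K)>0$.
\begin{itemize}
\item[(a)] A given $k\in\Cc$ has a given site of $A_k$ as its target at time $1$.
\item[(b)] A given site of $B$ receives a particle by time $1$.
\item[(c)] During $[0,1]$ all overlapping pairs in $\Cc$ are linked, and a given
channel $i$ with $X_i(h_0)\in B$ is linked to a member of $\Cc$.
\end{itemize}
\end{lemma}

\begin{proof}
With probability bounded below, the firings during $[0,1]$ of the channels that
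meet $B$ form any prescribed sequence of bounded length. If $k\in\Cc$ fires
repeatedly, each site of $A_k$ becomes its target within a bounded number of
steps. This gives (a) and (b). For (c), first fire some $k\in\Cc$ with
$X_i\in A_k$ until it hits $X_i$. Then treat the overlapping pairs $k,k'$ in
turn: fire $k'$ until $X_{k'}\in A_k$, and fire $k$ until it hits $X_{k'}$.
\end{proof}

Call $f$ \emph{admissible} if, for some $\Cc$, $B$ and $K$ as above, $f$ is a
function of the height differences in $B$ that vanishes when $\osc_Bh>K$. Write
$f_x(h)=f(h(x+\cdot))$ and define
\begin{gather*}
F_\ell(x,t)=\ell^{-2}\int_t^{t+\ell^2}\sum_y\pi_\ell(x-y)f_y(h_s)\,ds,\qquad
V_\ell(h;x,t)=\E_hF_\ell(x,t),\\
a_T(h;x)=T^{-1}\int_0^T\E_hf_x(h_s)\,ds.
\end{gather*}

\begin{lemma}\label{resp}
Let $f$ be admissible and $T\ge2$.
\begin{itemize}
\item[(a)] $\Var F_\ell(x,t)\le C(t+\ell^2)\ell^{-d-2}$.
\item[(b)] If $\ell^2\le T\le\ell^4$, then
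\[
\sum_x\int_0^T|V_\ell(h;x,t)-V_\ell(h';x,t)|\,dt\le C\sqrt T\,\log T\;\|h-h'\|_1 .
\]
\item[(c)] Suppose $h=h'$ outside a finite set $S$. Suppose that on each $A_i$
that meets $S$, all values of $h$ and $h'$ lie in one interval of length
$m\ge1$. Then
\[
\sum_x\bigl(a_T(h;x)-a_T(h';x)\bigr)^2\le Cm^2|S|/T .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $\nabla_if(h)=f(h+\delta_{X_i(h)})-f(h)$, so that $\sum_i\nabla_i$ is the
generator. Let $w$ solve \eqref{avg} with finitely supported initial values. By
Section \ref{walk},
\[
r(x,t):=\sum_iw_i(0)\nabla_i\bigl[\E_hf_x(h_t)\bigr]=\E\sum_iw_i(t)\nabla_if_x(h_t).
\]
Fix a channel $j$ in the translated family $x+\Cc$. Let $v_x(I)$ be the sum of
the total variations over the time interval $I$ of those $w_k$ for which $A_k$
meets $x+B$. We claim that
\be
\Bigl|\int_s^tr(x,\tau)\,d\tau\Bigr|\le C\,\E\bigl[v_x([s,t+1])+|w_j(s)|+|w_j(t)|\bigr].
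\label{key}
\ee
Write $w_i=w_j+(w_i-w_j)$. The part with $w_j$ equals
$\E\int_s^tw_j(\tau-)\,df_x(h_\tau)$, and integration by parts bounds it as
claimed. For the other part, suppose $\nabla_if_x(h_\tau)\ne0$. Then $X_i\in x+B$
and $\osc_{x+B}h_\tau\le K+1$. So with conditional probability at least $c$, the
event of Lemma \ref{link}(c) occurs in $[\tau,\tau+1]$. On this event
$|w_i(\tau)-w_j(\tau)|\le v_x([\tau,\tau+1])$, because linked channels have equal
values just after their common landing. Taking expectations and integrating over
$\tau$ proves \eqref{key}.

The expected number of landings that contribute to $v_x([s,t+1])$ is
$O(t-s+1)$. So the Cauchy--Schwarz inequality and \eqref{energy} give
\be
\sum_x\Bigl(\int_s^tr(x,\tau)\,d\tau\Bigr)^2\le C(t-s+1)\|w(0)\|_2^2 . \label{key2}
\ee

(a) By \eqref{key2} and duality, the integrand in \eqref{CO} for
$F=F_\ell(x,t)$ has $\ell^2$ norm at most $C\ell^{-1}\|\pi_\ell\|_2$.

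(b) It suffices to take $h'=h+\delta_y$. While the extra particle waits at $y$,
it affects $f_x$ only if $y\in x+B$ and $\osc_{x+B}h_t\le K+1$. By Lemma
\ref{link}(b) the total time spent so has bounded mean. When the wait ends,
restart with $w$ a point mass. By Pinsker's inequality, a landing $e$ raises the
entropy $-\sum_iw_i\log w_i$ by at least
$\|\Delta_ew\|_1^2/(2\sum_{i\in G_e}w_i)$. The mean entropy at time $3T$ is
$O(\log T)$, since the walk has bounded speed. Also
$\E\sum_{e\text{ in }[0,3T]}\sum_{i\in G_e}w_i\le CT$. Hence
$\E\sum_xv_x([0,3T])\le C\sqrt{T\log T}$. Apply \eqref{key} to the windows
$[t,t+\ell^2]$, divide by $\ell^2$, sum over $x$ and integrate over $t$. The
boundary terms contribute $O(T/\ell^2)=O(\sqrt T)$.

(c) We join $h$ and $h'$ to a common state by firings. Start an auxiliary
deposition process at $g_0=h\wedge h'$. Let each channel that meets $S$ fire at
rate $n$ until it has fired $n$ times, where $n=\lceil m\rceil\max|A_\alpha|$.
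Then $g_\infty\ge h\vee h'$ on $S$, and so $h\vee g_\infty=h'\vee g_\infty$.

Suppose $i$ fires and $y=X_i(g)$. If $g(y)<h(y)$, then $h\vee g$ does not change.
Otherwise $y=X_i(h\vee g)$, and $h\vee g$ gains a particle there. Therefore
\[
\E\,a_T(h\vee g_\infty;x)-a_T(h;x)=\int_0^\infty\E\sum_ib_i(t)\,\nabla_ia_T(h\vee g_t;x)\,dt,
\]
where $0\le b_i(t)\le n$, and $b_i(t)=0$ unless $i$ meets $S$ and has not yet
finished firing. We have $\E\|b(t)\|_2^2\le Cn^2|S|e^{-t/2}$. By \eqref{key2} the
right side has $\ell^2$ norm at most $Cn(|S|/T)^{1/2}$. The same holds for $h'$.
\end{proof}

\section{Proofs of regularity for the surface}\label{reg}

Say that $h$ is \emph{$(K,m)$-regular} on a set $\Lambda$ if
\[
|h(x)-h(y)|\le K|x-y|+m\qquad\text{for all }x,y\in\Lambda.
\]
We take $K$ to be a positive integer. The \emph{envelope}
$g(x)=\inf_{y\in\Lambda}(h(y)+K|x-y|)$ is $K$-Lipschitz on $\Z^d$, and
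$g\le h\le g+m$ on $\Lambda$. Replacing $h$ by $g$ outside $\Lambda$ gives a state
that is $(K,m)$-regular on $\Z^d$. Through Lemma \ref{local}, results for such
states apply locally to tempered states that are regular only on a box.

Fix a finite connected family $\Cc_0$ that contains all channels with
$|z_i|\le1$, and let $B_0$ be the union of their neighborhoods. Site $x$ is
\emph{$H$-calm} if $\osc_{x+B_0}h\le H$. For $f=\ind\{\osc_{B_0}h\le H\}$ we write
$F_\ell^H$ and $V_\ell^H$.

We first show that regularity implies calmness, and that calmness implies
regularity on a finer scale. An iteration then shows that irregular boxes are
extremely rare.

\subsection{Estimates around the mean profile}
In this subsection $h_0$ is deterministic and $(K,m)$-regular on $\Z^d$. Put
$u_\ell(\cdot,t)=\pi_\ell*\E h_t$. Comparing $h_0$ with its translates shows that
$\E h_t$ and $u_\ell$ are $(K,m)$-regular at all times. From
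$\partial_tu_\ell(x,t)=\E\sum_i\pi_\ell(x-X_i)$ we get
\be
|\partial_tu_\ell-q|\le C/\ell,\qquad|\nabla\partial_tu_\ell|\le C/\ell^2. \label{slow}
\ee
By \eqref{conn}, for a positive weight $\chi$ whose values at neighboring sites
have bounded ratio,
\be
\sum_i\chi(z_i)\bigl(\avg_{A_i}g-\min\nolimits_{A_i}g\bigr)\ge c\sum_x\chi|\nabla g| .
\label{coerc}
\ee

\begin{lemma}\label{cosh}
Let $1\le\ell\le m$ and $0\le s\le t\le\ell^3$. Suppose
$|u_\ell(y,\tau)-u_\ell(0,\tau)|\le K|y|+\ell$ for all $y$ and all
$\tau\in[t-s,t]$. Then, with constants $M,C,c$ that depend on $K$,
\[
\sum_y\pi_\ell(y)\,\E\cosh\frac{h_t(y)-u_\ell(0,t)}{M\ell}\le C+Ce^{Cm/\ell-cs/\ell^2}.
\]
\end{lemma}

\begin{proof}
Put $L=M\ell$, $v=(h_\tau-u_L(0,\tau))/L$, $\chi(x)=e^{-3K|x|/L}$, and
$W(\tau)=\E\sum\chi\cosh v$. By Taylor's formula and \eqref{slow},
\[
W'\le\frac1L\,\E\sum_i\bigl[(\chi\sinh v)(X_i)-\avg_{A_i}(\chi\sinh v)\bigr]+\frac C{L^2}W.
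\]
Since $X_i$ minimizes $\sinh v$ over $A_i$, \eqref{coerc} gives
\be
W'\le-\frac cL\,\E\sum\chi|\nabla\sinh v|+\frac{CK}{L^2}W. \label{W}
\ee

Next we claim that at every site $x$,
\be
\pi_\ell*\cosh v\le C\ell\,\pi_\ell*|\nabla\sinh v|+2\cosh(2\pi_\ell*v). \label{coshP}
\ee
Let $b$ be a median of $v$ under $\pi_\ell(x-\cdot)$, and assume $b\ge0$ by
symmetry. By \eqref{poinc}, $J=\pi_\ell*|\sinh v-\sinh b|$ is at most
$C\ell\,\pi_\ell*|\nabla\sinh v|$. The left side of \eqref{coshP} is at most
$1+\sinh b+J$. This suffices if $b\le2|\pi_\ell*v|$. Otherwise use the inequality
$\sinh b-\sinh v\ge(b-v)\sinh b/(2b)$, valid for $v\le b$. It gives
$J\ge\frac14\sinh b$, and the claim follows.

Sum \eqref{coshP} against $\chi$ and take $M$ large compared with $K$. Then
\eqref{W} becomes
\[
W'\le-\frac c{\ell L}W+\frac C{\ell L}\sum_x\chi(x)\,\E\cosh(2\pi_\ell*v(x)).
\]
By Lemma \ref{conc} the last expectation is at most
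$C\exp(2|u_\ell(x,\tau)-u_L(0,\tau)|/L)$. So the sum is at most $C\ell^d$ for
$\tau\in[t-s,t]$ and at most $C\ell^de^{Cm/\ell}$ before that. Also
$W(0)\le C\ell^de^{Cm/\ell}$. Integrate, and use $\pi_\ell\le C\ell^{-d}\chi$ and
$|u_L(0,t)-u_\ell(0,t)|\le CL$.
\end{proof}

For $\ell=m$ the hypothesis holds automatically, around any site. Thus
regularity persists:
\be
\text{for each $t\le m^3$, w.o.p.\ $h_t$ is $(K,m\log^3m)$-regular on $\Lambda_{m^2}$.}
\label{persist}
\ee

\begin{lemma}\label{calm}
{\rm(a)} Let $t+m^2\le m^3$. For all $x$,
\[
m^{-2}\int_t^{t+m^2}\pi_m*\E|\nabla h_s|(x)\,ds\le C(K).
\]
Consequently $V_m^H(h_0;x,t)\ge3/4$ for some $H=H(K)$.

{\rm(b)} For every $H$ there is $K'=K'(H)$, independent of $K$, with the
following property. Fix $0<\gamma\le1/100$. Let $m$ be large,
$\ell=m^{1-4\gamma}$, and $m^2\le t\le m^{5/2}$. Let $\Lambda\subset\Lambda_{m^2}$
be a set such that
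\be
V_\ell^H(h_0;y,s)\ge1/4\quad\text{for all $y$ within distance $3m$ of $\Lambda$ and all $s\in[t-m^2,t]$.}
\label{hyp}
\ee
Then w.o.p.\ $h_t$ is $(K'\vee(K+1),m^{1-\gamma})$-regular on $\Lambda$. If
$\Lambda$ is a cube, then w.o.p.\ $h_t$ is $(K',m^{1-\gamma})$-regular on
$\Lambda$.
\end{lemma}

\begin{proof}
Both parts come from one energy inequality. Let $\chi=\pi_{M\ell}(\cdot-x_0)$,
with $M$ to be chosen. For times up to $\ell^3$ define
\[
\Ec=\sum_{x,y}\chi(x)\pi_\ell(x-y)\,\E\bigl(h(y)-u_\ell(x)\bigr)^2,\qquad
\Ac=\sum_x\chi(x)\,\pi_\ell*\E|\nabla h|(x).
\]
For a function $g$ put $Qg(x)=\sum_\alpha(\avg_{x+A_\alpha}g-\min_{x+A_\alpha}g)$.
Let $\Phi=\pi_\ell*\E Qh$ and $\Psi=Qu_\ell$. Then $\Psi\le\Phi$ by convexity,
and $\sum\chi\Phi\ge c\Ac$ by \eqref{coerc}.

Since $u_\ell(x)$ minimizes the sum over $y$, its time derivative does not
contribute to $\Ec'$. So $\Ec'\le2\E\sum_iY(X_i)+C$, where
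$Y(y)=\sum_x\chi(x)\pi_\ell(x-y)(h(y)-u_\ell(x))$. As $\sum_y\E Y(y)=0$, we may
replace $Y(X_i)$ by $Y(X_i)-\avg_{A_i}Y$. For $k\in A_\alpha$,
\[
Y(z+k)=\sum_x\pi_\ell(x-z)\chi(x+k)\bigl(h(z+k)-u_\ell(x+k)\bigr).
\]
Replace $\chi(x+k)$ by $\chi(x)$. By \eqref{poinc} and Lemma \ref{conc} the total
error is at most $C(\Ac+1)/M$. What remains of $\E\sum_i[Y(X_i)-\avg_{A_i}Y]$ is
$-\sum\chi(\Phi-\Psi+\Xi)$, where
\[
\Xi(x)=\sum_{i=(z,\alpha)}\pi_\ell(x-z)\,
\E\Bigl[u_\ell(x+X_i-z)-\min_{x+A_\alpha}u_\ell\Bigr]\ge0.
\]
Thus, with constants that depend only on the rule,
\be
\Ec'\le-2\sum_x\chi(\Phi-\Psi+\Xi)+\frac CM\Ac+C. \label{E}
\ee

(a) Take $\ell=m$. Then $\Psi\le C(K)$ by regularity, and $\Ec\le C(K)m^2$ by
Lemma \ref{cosh}. Choose $M$ large and integrate \eqref{E} over $[t,t+m^2]$. Since
$\pi_m*\E|\nabla h|(x_0)\le CM^d\Ac$, the first claim follows. The second is
Markov's inequality.

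(b) Let $x_0$ be within distance $2m$ of $\Lambda$. By Lemma \ref{link}(a),
\[
\Xi(x,s)\ge c(H)\,\Psi(x,s)\sum_z\pi_\ell(x-z)\,\Pf(z\text{ is $H$-calm at time }s-1).
\]
Let $I=[s,s+\ell^2]$ lie in $[t-m^2,t]$. By \eqref{slow}, $\Psi(x,\cdot)$ varies
by $O(1)$ on $I$. So for $|x-x_0|\le m$, \eqref{hyp} gives
$\int_I\Xi\ge c\int_I\Psi-C\ell^2$, where we may take $c<1$. Hence
$\int_I(\Phi-\Psi+\Xi)\ge c\int_I\Phi-C\ell^2$. Sites with $|x-x_0|>m$ have
negligible weight. Choosing $M=M(H)$ large, we obtain
\be
\Ec(s+\ell^2)\le\Ec(s)-c\int_I\Ac+C\ell^2, \label{E2}
\ee
with constants that depend on $H$ but not on $K$.

By Lemma \ref{cosh} on scale $m$, heights within distance $2m$ of $x_0$ differ by
at most $m^{1+\gamma}$, except on an event whose contribution to $\Ec$ is
negligible. So \eqref{poinc} and Lemma \ref{conc} give
$\Ec\le Cm^{1+\gamma}\ell\Ac+C\ell^2$. Also $\Ec'\le C\Ac+C$ by \eqref{E}.
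Together these give $\Ec(s+\ell^2)\le Cm^{5\gamma}\int_I\Ac+C\ell^2$. Then
\eqref{E2} yields
\[
(1+cm^{-5\gamma})\,\Ec(s+\ell^2)\le\Ec(s)+C\ell^2.
\]
The first quarter of $[t-m^2,t]$ contains about $m^{8\gamma}/4$ consecutive
windows, and $\Ec$ is polynomially bounded. So from the end of that quarter on,
$\Ec\le Cm^{5\gamma}\ell^2=CL^2$, where $L=m^{1-3\gamma/2}$.

Sum \eqref{E2} over a stretch of time of length about $L^2$. The time average of
$\Ac$ there is at most $C(H)$, and hence so is that of
$\pi_\ell*\E|\nabla h|(x_0)$. Since $\pi_L=\lambda*\pi_\ell$, the same holds for
$|\nabla u_L|$ within distance $m$ of $\Lambda$. By \eqref{slow} this last
quantity varies by $O(1)$ over the stretch. Therefore $|\nabla u_L|\le K'(H)$
within distance $m$ of $\Lambda$, at all times in $[t-m^2/2,t]$.

Over distances larger than $m$, the slope of $u_L$ is at most $K+1$. So Lemma
\ref{cosh} applies around each $x\in\Lambda$, on scale $L$, with $s=m^2/2$ and
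constant $K'\vee(K+1)$. Its exponent $Cm/L-cs/L^2$ is negative. Hence w.o.p.\
$|h_t-u_L(\cdot,t)|\le m^{1-\gamma}/2$ on $\Lambda$, and both claims follow.
\end{proof}

\subsection{Local equilibrium}
From now on $h_0$ is planar with slope $\rho$. For $S\ge1$ write
$\langle Y_t\rangle_S=S^{-1}\int_0^S\E Y_t\,dt$. Lemma \ref{calm}(a) with $m$ of
order $\sqrt S$ gives
\be
\langle|\nabla h_t|(0)\rangle_S\le C. \label{first}
\ee
So $h_t$ is tempered w.o.p.\ at a uniformly distributed time $t\in[0,S]$. Any two
realizations of $h_0$ differ by at most $2C_0$. By monotonicity,
\be
\bigl|\E[h_t(x)\,|\,h_0]-\rho\cdot x-qt\bigr|\le3C_0. \label{mean}
\ee

\begin{proposition}\label{equil}
For each admissible $f$ the limit
$\nu_\rho(f)=\lim_{S\to\infty}\langle f(h_t)\rangle_S$ exists and is the same for
all planar initial states with slope $\rho$. For $S\ge\ell^{8/3}$,
\[
\langle|F_\ell(0,t)-\nu_\rho(f)|\rangle_S\le C\ell^{-1/6}.
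\]
\end{proposition}

\begin{proof}
Let $h,h'$ be random states whose increments are jointly translation invariant.
Change $h$ into $h'$ on a large box, apply Lemma \ref{resp}(b), and let the box
grow. For $\ell^2\le T\le\ell^4$ this gives
\be
\langle|V_\ell(h;0,t)-V_\ell(h';0,t)|\rangle_T\le CT^{-1/2}\log T\,\sup_x\E|h(x)-h'(x)|.
\label{respTI}
\ee

First we compare neighboring scales. The variable $F_{2\ell}(0,t)$ is an average
of the $F_\ell(x,t+s)$, over $s\le3\ell^2$ and over sites $x$ with mean norm
$O(\ell)$. Take $T=\ell^{5/2}$ and replace $t$ by $t+r$, with $r$ uniform on
$[0,T]$. This costs $O(T/S)$. By Lemma \ref{resp}(a), at a further cost of
$O(\ell^{-1/4})$ we may replace $F_\ell(0,t+r)$ by $V_\ell(h_t;0,r)$, and
$F_\ell(x,t+s+r)$ by $V_\ell(h';0,r)$, where
$h'=h_{t+s}(x+\cdot)-\lfloor qs\rfloor$. The process $\pi_\ell*h(0)$ has drift
$q+O(1/\ell)$, and its martingale part has variance $O(s)$. So \eqref{first} gives
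$\langle|h'(0)-h_t(0)|\rangle_S\le C(|x|+\ell)$. By \eqref{respTI},
\be
\langle|F_{2\ell}(0,t)-F_\ell(0,t)|\rangle_S\le C\ell^{-1/5}+C\ell^{5/2}/S. \label{dyadic}
\ee

Now let $L$ be of order $S^{3/8}$ and put $\mu(t)=\E F_L(0,t)$. By Lemma
\ref{resp}(a), $F_L(0,t)$ is within $CS^{-1/16}$ of $V_L(h_0;0,t)$ in mean, for
$t\le S$. Let $h'_s$ be an independent copy of the process. Compare $h'_s$ with
its average on scale $S^{1/3}$, using \eqref{first}, \eqref{mean} and Lemma
\ref{conc}. This shows that $\sup_x\E|h'_s(x)-\rho\cdot x-qs|\le CS^{1/3}$ on
average over $s\in[0,S]$. By \eqref{respTI} and Jensen's inequality,
\[
\langle|V_L(h_0;0,t)-\mu(t+s)|\rangle_S\le CS^{-1/7},
\]
both for $s=0$ and on average over $s\in[0,S]$. It follows that
$\langle|\mu(t)-\langle\mu\rangle_S|\rangle_S\le CS^{-1/7}$. Hence
$\langle f(h_t)\rangle_{S'}$ varies by $O(S^{-1/7})$ over $S'\in[S/2,S]$. So the
limit $\nu_\rho(f)$ exists, and
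$\langle|F_L(0,t)-\nu_\rho(f)|\rangle_S\le CS^{-1/16}$. Add \eqref{dyadic} over
the scales from $\ell$ to $L$. Finally, \eqref{respTI} for two independent planar
states shows that they give the same limit.
\end{proof}

By \eqref{first} the time-averaged laws of the increments are tight. Admissible
functions determine a law, so these laws converge to a probability measure
$\nu_\rho$. It is invariant because the increment process is Feller.

\subsection{Irregular boxes are rare}
Fix $\kappa=1/(100d)$ and $\gamma_0=\kappa/(32(d+2))$. Let $\Rc(K,m)$ be the set
of states that are $(K,m)$-regular on $\Lambda_{m^{1+\kappa}}$. Put
\[
p_K(m)=\sup_{S\ge1}\,\langle\ind\{h_t\notin\Rc(K,m)\}\rangle_S.
\]

\begin{proposition}\label{regular}
For every $A$ there are $K$ and $C$ such that $p_K(m)\le Cm^{-A}$ for all $m\ge1$.
\end{proposition}

\begin{proof}
Let $K\ge|\rho|$. By \eqref{persist},
\be
h_t\in\Rc(K,m)\text{ w.o.p., uniformly over }t\le m^{2.9}. \label{early}
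\ee

\emph{Step 1: a small exponent.} Choose $H$ so that the origin is $H$-calm with
$\nu_\rho$-probability at least $3/4$. Fix $K\ge K'(H)\vee|\rho|$. For a fixed
$S$ let $p(m)=\langle\ind\{h_t\notin\Rc(K,m)\}\rangle_S$. We claim that
\be
p(m^{1-\gamma_0})\le p(m)+Cm^{-1/10}. \label{start}
\ee
By \eqref{early} we may assume $S\ge m^{8/3}$ and consider only $t\ge m^2$. Put
$\ell=m^{1-4\gamma_0}$. Suppose that $h=h_{t-m^2}$ is tempered, lies in
$\Rc(K,m)$, and satisfies
\be
V_\ell^H(h;y,s)\ge1/2\qquad\text{for }y\in\Lambda_{m^{1+\kappa}},\ s\le m^2. \label{net}
\ee
Then Lemmas \ref{local} and \ref{calm}(b) give $h_t\in\Rc(K,m^{1-\gamma_0})$
w.o.p. The function $V_\ell^H$ is Lipschitz in $(y/\ell,s/\ell^2)$. So
\eqref{net} holds if $V_\ell^H\ge5/8$ on a net of $Cm^{\kappa d}(m/\ell)^{d+2}$
points. By Proposition \ref{equil}, this fails at a given point with time-averaged
probability $O(\ell^{-1/6})$. A union bound gives \eqref{start}.

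Apply \eqref{start} along the scales $m^{(1-\gamma_0)^{-k}}$, $k\ge1$. Along them
$p$ tends to zero by \eqref{early}. We conclude that $p_K(m)\le Cm^{-1/10}$.

\emph{Step 2: a better exponent.} Put $J=4d+1$, $\gamma_j=4^{-j}\gamma_0$ and
$T=\lceil m^{2+\kappa}\rceil$. We show that for every $K$ there is $\bar K$ such
that, from any tempered initial state in $\Rc(K,m)$,
\be
h_{JT}\in\Rc(\bar K,m^{1-\gamma_J})\quad\text{w.o.p.} \label{step}
\ee
With \eqref{early} this gives $p_{\bar K}(m^{1-\gamma_J})\le p_K(m)$, up to a
negligible term. Each use of this inequality multiplies the exponent of Step 1 by
$(1-\gamma_J)^{-1}$, so \eqref{step} implies the proposition.

Let $n=2\lceil m\log^3m\rceil$, $\ell_j=n^{1-4\gamma_j}$, and
$\Lambda^j=\Lambda_{2^{-j-1}m^{1+\kappa}}$. By \eqref{persist} and locality,
w.o.p.\ $h_t$ is $(K,n/2)$-regular on $\Lambda^0$ at all integer times $t\le JT$.
Tile $\Z^d$ by cubes of side $n$. We construct constants $K_j\ge K$ and integer
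stopping times $t_j\le jT$ such that w.o.p.
\be
\begin{gathered}
\text{$h_{t_j}$ is $(K_j,\ell_j)$-regular on $\Lambda^j\setminus S_j$,}\\
\text{where $S_j$ is a union of $b_j\le Cm^{\kappa d-j\kappa/4}$ cubes.}
\end{gathered}
\label{induct}
\ee
For $j=0$ take $t_0=0$ and let $S_0$ cover $\Lambda^0$.

Assume \eqref{induct} and condition on $h=h_{t_j}$. Let $g_0$ be its
$K$-Lipschitz envelope from $\Lambda^j$. Let $g_1$ be its $K_j$-Lipschitz envelope
from $\Lambda^j\setminus S_j$, or $g_1=g_0$ if that set is empty. Let $g$ be the
pointwise median of $g_0-n/2$, $g_1$ and $g_0+n/2$. Then $g$ is $K_j$-Lipschitz
and $g\le h\le g+\ell_j$ on $\Lambda^j\setminus S_j$. By locality we may replace
$h$ by $g$ outside $\Lambda^j$. This makes $h$ $(K,n)$-regular on $\Z^d$. Let
$h'$ equal $g$ on $S_j$ and $h$ elsewhere. Then $h'$ is $(K_j,\ell_j)$-regular on
$\Z^d$, and $\|h-h'\|_1\le n^{d+1}b_j$.

By Lemma \ref{calm}(a), $V^H_{\ell_j}(h';x,s)\ge3/4$ for all $x$ and $s\le T$,
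with $H=H(K_j)$. By Lemma \ref{resp}(b) there is an interval
$I=[\tau-n^2,\tau]\subset[0,T]$, with $\tau$ an integer, such that
\[
\sum_x\int_I|V^H_{\ell_j}(h;x,s)-V^H_{\ell_j}(h';x,s)|\,ds
\le C\,\frac{n^2}{T}\,\sqrt T\log T\;n^{d+1}b_j.
\]
Call a cube bad if $V^H_{\ell_j}(h;x,s)<1/4$ for some $x$ in it and some $s\in I$.
By the Lipschitz property of $V^H_{\ell_j}$, the left side is at least
$c\ell_j^{d+2}$ times the number of bad cubes. Let $S_{j+1}$ be the union of the
cubes within distance $3n$ of a bad cube. Then
\[
b_{j+1}\le C\Bigl(\frac n{\ell_j}\Bigr)^{d+2}\frac{n\log T}{\sqrt T}\,b_j\le m^{-\kappa/4}b_j.
\]
Lemma \ref{calm}(b), with $n$ in place of $m$ and $\gamma=\gamma_j$, now gives
\eqref{induct} for $j+1$ with $t_{j+1}=t_j+\tau$.

For large $m$ we have $b_J<1$, so $S_J$ is empty. Apply \eqref{persist} and
locality from time $t_J$ to time $JT$. This proves \eqref{step} with
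$\bar K=K_J$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-inv}]
Convergence and invariance were shown after Proposition \ref{equil}. Proposition
\ref{regular} gives
\be
\sup_{S\ge1}\langle|\nabla h_t|(0)^p\rangle_S<\infty\qquad\text{for every }p. \label{moments}
\ee
So the moment bounds and the mean $\rho$ pass to the limit.
\end{proof}

\subsection{Open sites}
Call $x$ \emph{open} during a time interval if all overlapping pairs in
$x+\Cc_0$ are linked during that interval. The next result shows that there are
too few closed sites to form a barrier.

\begin{proposition}\label{open}
Let $E_R(t)$ be the event that more than $R^{d-3/2}$ sites of $\Lambda_R$ are not
open during $[t,t+R^2]$. For every $A$,
$\sup_{S\ge1}\langle\ind_{E_R(t)}\rangle_S\le C_AR^{-A}$.
\end{proposition}

\begin{proof}
Let $\e=1/20$ and $m=R^\e$, and let $T$ be a multiple of $m^2$ of order
$R^{2-\e}$. Call a state \emph{fine} if it has these two properties:
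\begin{itemize}
\item[(i)] It is tempered, and its translates by all $x\in\Lambda_{5R}$ lie in
$\Rc(K,m)$.
\item[(ii)] With probability at least $0.9$, the process started from it
satisfies (i) at all multiples of $m^2$ up to $T$.
\end{itemize}
Use Proposition \ref{regular}, a union bound and Markov's inequality. For any
$A'$ we can choose $K$ so that $h_t$ fails to be fine with time-averaged
probability $O(R^{-A'})$. Shifting $t$ by at most $R^2$ costs a factor of at most
$1+R^2$, so the same is true of such shifted times.

Let $h$ be fine. Let $a(x)=a_T(h;x)$ for the indicator of $H(K)$-calmness. By
Lemma \ref{calm}(a), locality and (ii), $\pi_m*a\ge0.6$ on $\Lambda_R$.

Let $h'$ equal $h(\cdot+e_k)$ on $\Lambda_{4R}$ and $h$ elsewhere. By locality,
$a_T(h';x)-a(x+e_k)$ is negligible on $\Lambda_{3R/2}$. So Lemma \ref{resp}(c)
gives $\sum_{\Lambda_{3R/2}}|\nabla a|^2\le Cm^2R^d/T$. Consequently
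\[
\sum_{x\in\Lambda_R}(a-\pi_m*a)^2(x)\le Cm^4R^d/T\le CR^{d-7/4}.
\]
Thus $a\ge1/2$ on $\Lambda_R$, apart from an exceptional set of at most
$CR^{d-7/4}$ sites. A site with $a(x)\ge1/2$ is calm at some time in $[0,T]$ with
probability at least $1/2$. By Lemma \ref{link}(c) it is open during $[0,T+1]$
with probability at least $c$.

Repeat this from the times $t+k(T+1)$, $0\le k<R^{\e/2}$. These trials end before
$t+R^2$. If all the starting states are fine, the exceptional sets together
contain at most $R^{d-3/2}$ sites. The probability that all starting states are
fine and a given site is never exceptional and never open is at most
$(1-c)^{R^{\e/2}}$. A union bound over sites finishes the proof.
\end{proof}

Call the box $(x+\Lambda_R)\times[s,s+R^2]$ \emph{good} if its open sites have a
nearest-neighbor component that contains at least a fraction $1-4^{-d}$ of
$x+\Lambda_R$. We call this component the \emph{giant}. By the isoperimetric
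inequality in a cube, removing $o(R^{d-1})$ sites leaves a component of density
$1-o(1)$. So for every $A$ and $S\ge1$,
\be
\langle\ind\{\Lambda_R\times[t,t+R^2]\text{ is not good}\}\rangle_S\le C_AR^{-A}. \label{good}
\ee

\section{Proof of the limit theorem for the walk}\label{walkproof}

\subsection{Harmonic functions in the stationary environment}
Let $\hat\Pf$ be the law of $\omega$ for the stationary increment process with
marginal $\nu_\rho$ and time running over $\R$. Let $\theta_{x,s}$ denote
space-time shifts. If $b$ is a bounded function of the landings in a bounded
region and $\zeta\in C_c(\R^d\times(0,\infty))$, then for the process started
from $h_0$,
\be
N^{-d-2}\sum_x\int\zeta(x/N,s/N^2)\,b(\theta_{x,s}\omega)\,ds\longrightarrow\hat\E b\int\zeta
\qquad\text{in }L^1(\Pf).
\label{ergodic}
\ee
Indeed, we may replace $b(\theta_{x,s}\omega)$ by its conditional expectation
given $\Fc_{s-C}$, because the differences are uncorrelated at distant times. By
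finite speed of propagation and \eqref{first}, this conditional expectation is
approximated by admissible functions. For those, Proposition \ref{equil} applies.
The bound in that proposition passes to $\hat\Pf$, so the same argument shows that
$\hat\Pf$ is ergodic under space-time shifts. Bound \eqref{good} also passes to
$\hat\Pf$. By Poincar\'e recurrence and Lemma \ref{link}(c), every site is
$\hat\Pf$-almost surely open during $[0,T]$ for some $T$.

Form a graph whose vertices are the landings. For $i\in G_e$, an edge $(e,i)$
leads from $e$ to the next landing whose group contains $i$. Under $\hat\Pf$ this
graph is connected. For a function $\psi$ on the vertices, let $\psi(i,s)$ be its
value at the first landing after time $s$ whose group contains $i$. Abbreviate
$\psi(x,s)=\psi((x,1),s)$. The \emph{gradient} $\xi(e,i)$ of $\psi$ is its
increment along the edge $(e,i)$. Call $\psi$ \emph{harmonic} if
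$\sum_{i\in G_e}\xi(e,i)=0$ for all $e$. This says that $\psi(i,s)$ is a backward
solution.

Consider edge fields $\xi(\omega;e,i)$ that are covariant under shifts, with norm
given by
\[
\|\xi\|^2=\hat\E\sum_{e\text{ in }\{0\}\times[0,1]}\ \sum_{i\in G_e}\xi(e,i)^2.
\]
They form a Hilbert space, in which bounded local fields are dense. Let $\Hc$ be
the subspace of gradients of harmonic functions. It is defined by the conditions
$\sum_i\xi(e,i)=0$ and by the vanishing of signed sums around finite cycles. The
\emph{flux} of $\xi\in\Hc$ is
\[
j(\xi)=\hat\E\sum_{e\text{ in }\{0\}\times[0,1]}\ \sum_{i\in G_e}z_i\,\xi(e,i)\in\R^d.
\]

To define the slope of $\xi$ we use the giants. Fix a cutoff
$R_0\in\{1,2,4,\dots,\infty\}$ and a time $s$. Let $R(x)$ be the least power of
$2$ such that the boxes at $(x,s)$ of all dyadic sizes from $R(x)$ to $R_0$ are
good. Let the \emph{anchor} $y(x)$ be the lexicographically first site of the
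giant of size $R(x)$. If there is no such power, put $y(x)=x$.

Giants of consecutive sizes at $x$ intersect, and so do giants of equal size at
$x$ and $x+e_k$. Hence, when $R(x)$ and $R(x+e_k)$ exist,
\be
\psi(y(x+e_k),s)-\psi(y(x),s)=\Sigma_k^{R_0}(\xi;x,s), \label{path}
\ee
where the right side is the signed sum of $\xi$ along a simple path. We choose
this path by a fixed local rule, within bounded distance of the box of size
$R(x)\vee R(x+e_k)$. If one of the two sizes does not exist, put
$\Sigma_k^{R_0}=0$.

If $R(x)=R>1$, the box of size $R/2$ is not good. The paths for two cutoffs
$R_0<R_1$ agree unless a box of size between $R_0$ and $R_1$ is not good. So the
Cauchy--Schwarz inequality and \eqref{good} give
\be
\hat\E\bigl|\Sigma_k^{R_1}-\Sigma_k^{R_0}\bigr|\le C\|\xi\|\sum_{\text{dyadic }R\ge R_0}R^{d+2-A/2}
\le C\|\xi\|/R_0.
\label{cutoff}
\ee
Therefore the \emph{slope} $p(\xi)=(\hat\E\,\Sigma_k^\infty(\xi;0,0))_{k\le d}$
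satisfies
\be
|p(\xi)|\le C\|\xi\|. \label{slope}
\ee

\begin{lemma}\label{identity}
For every $\xi\in\Hc$, $\|\xi\|^2=2\,p(\xi)\cdot j(\xi)$.
\end{lemma}

\begin{proof}
Let $\psi$ have gradient $\xi$ and $\psi(0,0)=0$. Write $p=p(\xi)$ and
$j=j(\xi)$. By \eqref{path} and the ergodic theorem, $\psi(y(ne_k),0)/n$
converges to a limit with mean $p_k$. Differences such as $\psi(y(x),0)-\psi(x,0)$
and $\psi(x+x',s)-\psi(x,0)$ are finite and stationary in $x$. So the limit is
invariant under all shifts, and it equals $p_k$. Moving along one axis at a time
and using stationarity, we get
\be
N^{-1}\psi(i,sN^2)-p\cdot z_i/N-\beta_N(s)\longrightarrow0\quad\text{in probability,}
\label{sublin}
\ee
uniformly over $|z_i|\le CN$ and $s$. Here $\beta_N(s)=\psi(0,sN^2)/N$.

Let $\zeta_0\in C_c^\infty(\R^d)$ have integral $1$, and put
$\zeta(x)=\zeta_0(x)e^{-\im p\cdot x}$, where $\im=\sqrt{-1}$. Define
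\[
Y(s)=N^{-d}\sum_i\zeta(z_i/N)\,e^{\im\psi(i,sN^2)/N}.
\]
By \eqref{sublin}, $Y(s)-qe^{\im\beta_N(s)}\to0$ in $L^1$. By Taylor's formula and
harmonicity, the jump of $Y$ at a landing $e$ on site $x$ is
\[
N^{-d-2}e^{\im\psi(e)/N}\sum_{i\in G_e}
\Bigl[\im\,\nabla\zeta(x/N)\cdot(z_i-x)\,\xi(e,i)-\tfrac12\zeta(x/N)\,\xi(e,i)^2\Bigr]
\]
plus an error. The errors add up to $o(1)$ in $L^1$, since $\xi$ is square
integrable.

Divide space-time into blocks of large fixed size. As $N\to\infty$, the factors
$e^{\im\psi(e)/N}$, $\zeta$ and $\nabla\zeta$ become constant on a block. By the
$L^1$ ergodic theorem, block averages of the remaining factors are close to $j$
and $\|\xi\|^2$. With \eqref{sublin} and $\int\nabla\zeta_0=0$ we obtain, for each
$t\in[0,1]$,
\[
e^{\im\beta_N(t)}-1-\delta\int_0^te^{\im\beta_N(s)}\,ds\longrightarrow0\ \text{ in }L^1,
\qquad\delta=q^{-1}\bigl(p\cdot j-\tfrac12\|\xi\|^2\bigr).
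\]
Gronwall's inequality gives $e^{\im\beta_N(1)}\to e^\delta$ in $L^1$. The left
side has modulus one and $\delta$ is real, so $\delta=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-walk}}
Assume $\varphi\ne0$. For a landing $e$ at time $s\le t_N$ and $i\in G_e$, put
$\xi_N(e,i)=N(u_N(i,s)-u_N(i,s-))$. We have $|u_N|\le\|\varphi\|_\infty$, and by
\eqref{energy},
\be
N^{-d}\sum_iu_N(i,s)^2+N^{-d-2}\sum_{e\text{ in }(s,t_N]}\ \sum_{i\in G_e}\xi_N(e,i)^2
=q\|\varphi\|_{L^2}^2+o(1).
\label{energyN}
\ee
Pass to a subsequence along which
$q^{-1}\sum_\alpha\E u_N((\lfloor Nx\rfloor,\alpha),sN^2)$ converges weakly in
$L^2(\R^d\times[0,t])$ to some $\bar u$. By \eqref{energyN}, \eqref{ergodic} and
the Riesz representation theorem, along a further subsequence there is a square
integrable family of covariant fields $\xi_{x,s}$ such that
\be
\E\,N^{-d-2}\sum_{e=(x,s)}\ \sum_{i\in G_e}\zeta(x/N,s/N^2)\,\xi_N(e,i)\,b(e,i)
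\longrightarrow\iint\zeta\,(\xi_{x,s},b)\,dx\,ds
\label{twoscale}
\ee
for all test functions $\zeta$ and bounded local fields $b$. Moreover, for each
$s_0$, the integral of $\|\xi_{x,s}\|^2$ over $s\ge s_0$ is at most the lower
limit of the mean of the second term in \eqref{energyN} at $s=s_0N^2$.

The space $\Hc$ is defined by countably many local linear relations. Each
$\xi_N$ satisfies them between times $0$ and $t_N$. So $\xi_{x,s}\in\Hc$ for almost
every $(x,s)$.

\emph{The slope.} We claim that $p(\xi_{x,s})=\nabla\bar u(x,s)$. Let
$\zeta\in C_c^\infty(\R^d\times(0,t))$ and consider
\be
\E\,N^{-d-2}\sum_x\int\zeta(x/N,s/N^2)\,\Sigma_k^{R_0}(\xi_N;x,s)\,ds. \label{tested}
\ee
For fixed $R_0$, \eqref{twoscale} shows that this converges to
$\iint\zeta\,\hat\E\Sigma_k^{R_0}(\xi_{x,s};0,0)$. The proof of \eqref{cutoff},
now with \eqref{good} and \eqref{energyN}, shows that raising the cutoff to a
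power of $2$ of order $\sqrt N$ changes \eqref{tested} by $O(1/R_0)$. So with
this larger cutoff, \eqref{tested} converges to $\iint\zeta\,p_k(\xi_{x,s})$.

For the larger cutoff the sizes $R(x)$ exist except on a negligible set. So we may
use \eqref{path} with $\psi=Nu_N$ and sum by parts. Up to $o(1)$, this turns
\eqref{tested} into
\[
-\E\,N^{-d-2}\sum_x\int\partial_k\zeta(x/N,s/N^2)\,u_N(y(x),s)\,ds.
\]
Suppose $R(x)\le R_1$ and all sites of $x+\Lambda_{R_1}$ are open during
$[s,s+T_1]$. Then $|u_N(y(x),s)-u_N((x,\alpha),s)|$ is at most $1/N$ times the sum
of $|\xi_N|$ over a box of fixed size. By \eqref{good} and \eqref{ergodic}, the
complementary event has small average probability if $R_1$ and then $T_1$ are
large. Hence the last display converges to $-\iint\bar u\,\partial_k\zeta$. This
proves the claim.

\emph{The equation.} Let $\zeta\in C_c^\infty(\R^d)$. At a landing $e$ on site
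$x$, the sum $\sum_i\zeta(z_i/N)u_N(i,s)$ jumps by
\[
N^{-2}\nabla\zeta(x/N)\cdot\sum_{i\in G_e}(z_i-x)\,\xi_N(e,i)
+O\Bigl(N^{-3}\sum_{i\in G_e}|\xi_N(e,i)|\Bigr).
\]
By \eqref{twoscale}, in the weak sense,
\be
q\,\partial_s\bar u+\nabla\cdot j(\xi_{x,s})=0,\qquad\bar u(\cdot,t)=\varphi. \label{weak}
\ee
In particular $\bar u\ne0$. The gradient of a nonzero function in $L^2(\R^d)$
cannot lie in a proper subspace, so $p:\Hc\to\R^d$ is onto. By Lemma
\ref{identity} it is also one-to-one. Let $D$ be the symmetric part of the matrix
$q^{-1}j\circ p^{-1}$. It depends only on $\hat\Pf$. By Lemma \ref{identity} and
\eqref{slope},
\[
2q\,v\cdot Dv=\|p^{-1}(v)\|^2\ge c|v|^2,\qquad v\in\R^d.
\]
So $D$ is positive definite. Now \eqref{weak} reads
$\partial_s\bar u+\nabla\cdot D\nabla\bar u=0$, and therefore
$\bar u(\cdot,s)=P_{t-s}\varphi$.

\emph{Strong convergence.} We have
$\|\xi_{x,s}\|^2=2q\nabla\bar u\cdot D\nabla\bar u$. By \eqref{energyN} and the
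remark after \eqref{twoscale},
\[
\limsup_N\,\E N^{-d}\sum_iu_N(i,sN^2)^2\le q\|\varphi\|_{L^2}^2
-2q\int_s^t\!\!\int\nabla\bar u\cdot D\nabla\bar u=q\|\bar u(\cdot,s)\|_{L^2}^2.
\]
Expand the square in the statement of the theorem. Use this bound for the first
term and weak convergence for the cross term. The result is $0$ along our
subsequence. Since every subsequence has such a further subsequence, the theorem
follows. \qed

\section{Proofs of the limit theorems for the height}\label{heightproof}

\subsection{Proof of Theorem \ref{thm-main}}
Apply \eqref{CO} to $z_N(t,\varphi)$. The integrand is $N^{-1-d/2}$ times the
conditional expectation of the backward solution with terminal values
$\varphi(X_i(h_{N^2t})/N)$. These values differ from $\varphi(z_i/N)$ by
$O(N^{d/2-1})$ in $\ell^2$. So Theorem \ref{thm-walk}, Jensen's inequality and the
isometry give
\[
z_N(t,\varphi)-N^{-1-d/2}\sum_i\int_0^{N^2t}P_{t-s/N^2}\varphi(z_i/N)\,dM_i(s)\longrightarrow0
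\qquad\text{in }L^2.
\]
The integrands here are deterministic and tend to zero uniformly. The covariances
of the integrals are Riemann sums for the covariance in the theorem. By the
formula for the characteristic function of a Poisson integral, any finite
collection of them converges to the stated Gaussian limit. \qed

\subsection{Proof of Theorem \ref{thm-1d}}
We show that the normalized height is close in $L^2$ to the Poisson integral of
the heat kernel. The finite-dimensional limit and the variance asymptotics then
follow as above. By translation invariance and \eqref{mean}, it suffices to treat
$h_T(0)-\E[h_T(0)\,|\,h_0]$ with $T=N^2t$.

By \eqref{moments}, for every $p$ we have $\E|\nabla h_s|(0)^p\le C_pN^2$ for some
$s\in[T-1,T]$, and hence for $s=T$. So we may replace $h_T(0)$ by
$\pi_\ell*h_T(0)$ with $\ell=N^{1/4}$. Let $U$ be the backward solution with
terminal values $\pi_\ell(X_i(h_T))$. It is nonnegative and has total mass
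$q+O(1/\ell)$. Let $k_r$ be the kernel of $P_r$. By \eqref{CO} it suffices to show
\be
N^{-1}\int_0^T\E\sum_i\bigl(U(i,s)-k_{T-s}(z_i)\bigr)^2\,\ind\{T-s\ge1\}\,ds\longrightarrow0.
\label{goal}
\ee

\emph{A Nash estimate.} Let $\vartheta(x,s)$ be the least integer $n\ge1$ such
that $x$ is open during $[s,s+n]$. Let $\Theta(x,s)$ be $\vartheta^3$ times the
number of landings in $(x+B_0)\times[s,s+\vartheta]$. In $d=1$, Proposition
\ref{open} leaves no closed sites. So $\langle\Theta(0,s)^p\rangle_T\le C_p$ for
all $p$.

Let $\ell^2\le\tau\le T/4$ and $s\in[T-4\tau,T-2\tau]$. The event
$\vartheta>\tau$ has negligible probability, and we omit its contribution. Let
$\Delta(s)$ be the sum over $x$ of $\vartheta^{-3}\sum_e\|\Delta_eU\|_2^2$, where
$e$ runs over the landings counted in $\Theta(x,s)$. Summing over the possible
values of $\vartheta$ and using \eqref{energy}, we get
\[
\int_{T-4\tau}^{T-2\tau}\Delta(s)\,ds\le C\|U(\cdot,T-\tau)\|_2^2.
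\]

Divide $\Z$ into blocks of length about $\sqrt\tau$, indexed by $b\in\Z$. Let
$m_b$ be the mass of $U(\cdot,s)$ in block $b$, and let $\Theta_b$ be the average
of $\Theta(\cdot,s)$ there. Apply \eqref{davies} to the indicator of a block and
use translation invariance. This gives $\E m_b\le Ce^{-c|b|}$. As in the proof of
\eqref{key}, differences of $U(\cdot,s)$ within $x+\Cc_0$ are bounded by the jumps
of these values during $[s,s+\vartheta]$. So by the Cauchy--Schwarz inequality,
the variation of $U(\cdot,s)$ over the channels of block $b$ is at most
\be
C\tau^{1/4}\,\Theta_b^{1/2}\Delta(s)^{1/2}. \label{TV}
\ee
The maximum over a block is at most the mean plus the variation. Hence
\[
\|U(\cdot,s)\|_2^2\le C\tau^{-1/2}+C\tau^{1/4}\Bigl(\sum_bm_b\Theta_b\Bigr)^{1/2}\Delta(s)^{1/2}.
\]
Put $g(\tau)=\sqrt\tau\,\|U(\cdot,T-\tau)\|_2^2$, and let $\bar\Theta$ be the
average of $\sum_bm_b\Theta_b$ over $s$. Since $\|U(\cdot,s)\|_2$ is
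nondecreasing in $s$, averaging gives
\[
g(4\tau)\le C+C\,\bar\Theta^{1/2}g(\tau)^{1/2}.
\]
By H\"older's inequality, $\|\bar\Theta\|_{L^4(\Pf)}\le C(N^2/\tau)^{1/8}$. Also
$g(\tau)\le C$ for $\tau\le\ell^2$. Induction yields
\be
\|g(\tau)\|_{L^4(\Pf)}\le C(N^2/\tau)^{1/8},\qquad0<\tau\le T. \label{nash}
\ee

\emph{Conclusion.} By \eqref{nash}, the times with $T-s\le\delta N^2$ contribute
$O(\delta^{3/8})$ to \eqref{goal}. On the remaining times the integrand,
multiplied by $N$, is uniformly integrable. So convergence in probability is
enough there.

Take $\tau=\e N^2$ with $\e$ much smaller than $\delta$. Choose a deterministic
time $t_N\in[T-4\tau,T-2\tau]$ at which $\E\Delta\le C_\e N^{-3}$ and
$\E\Theta^8\le C_\e$. By \eqref{TV} and the bound on $\E m_b$, the random
functions $x\mapsto NU((\lfloor Nx\rfloor,\alpha),t_N)$ are tight in $L^2(\R)$,
and their dependence on $\alpha$ vanishes in the limit.

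The backward evolution is a linear contraction. By approximation with finitely
many test functions, Theorem \ref{thm-walk} therefore applies in probability to
these terminal values, along any subsequence on which $t_N/N^2$ converges. So
before time $t_N$, $U$ is asymptotically the heat flow of $U(\cdot,t_N)$. The
latter has mass $1+o(1)$ for each $\alpha$, at mean distance $O(\sqrt\e N)$ from
the origin. For $T-s\ge\delta N^2$ its heat flow is thus close to $k_{T-s}$ when
$\e$ is small. Let $N\to\infty$, then $\e\to0$, then $\delta\to0$. This proves
\eqref{goal}. \qed

\end{document}
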